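\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\jx}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Resonances for obstacles in odd dimensions]{Resonances for obstacles in odd dimensions: optimal lower bounds under localized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

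\begin{abstract}
Let $\cO\subset\R^n$, $n\ge3$ odd, be any smooth obstacle, and let $\cB$ be any ball meeting its boundary. We prove that for a generic deformation of $\cO$ inside $\cB$, the counting function of the Dirichlet resonances satisfies $\limsup r^{-n}N(r)>0$, which matches Melrose's upper bound. If $n\equiv3\pmod4$, then along every monotone deformation $N(r)\ge cr^n$ for all large $r$, except on a parameter set of Hausdorff dimension zero. The main step holds for every obstacle. It is a power-saving bound on the number of small eigenvalues of the scattering matrix at imaginary frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Waves outside a bounded obstacle oscillate and decay at complex frequencies called resonances. The number of these frequencies in a large disc is bounded above by a multiple of the Weyl law for a bounded domain. Whether there is a matching lower bound is a long-standing problem in odd dimensions; see \cite{DZ,Z17} for background and \cite[\S1]{C17} for a discussion of this problem.

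Throughout, $n\ge3$ is odd. An \emph{obstacle} is a nonempty bounded open set $\cO\subset\R^n$ with smooth boundary $\Gamma$ and connected exterior $\Omega=\R^n\setminus\overline{\cO}$. The cutoff Dirichlet resolvent $\chi(-\Delta_\Omega-\lambda^2)^{-1}\chi$ continues meromorphically from $\Im\lambda>0$ to $\mathbb C$. Its poles $\lambda_j$, repeated according to multiplicity, are the resonances, and we set
\[
N(r)=N_{\cO}(r)=\#\{j:|\lambda_j|\le r\}.
\]
Melrose \cite{M84} proved that
\begin{equation}\label{eq:upper}
N(r)\le Cr^n,\qquad r\ge1.
\end{equation}
Our aim is to show that any obstacle can be made to attain this bound by an arbitrarily small change of an arbitrarily small piece of its boundary.

For a general obstacle, the best lower bound we know of is $cr^{n-1}$. It is due to Lax and Phillips \cite{LP}, who counted purely imaginary resonances; see also Beale \cite{Beale}. The order $r^n$ is attained by balls \cite{St06}, and by certain strongly trapping obstacles, which have many quasimodes \cite{St99}. Christiansen \cite{C06} proved that $\limsup\log N(r)/\log r=n$ for generic star-shaped obstacles. There are generic results for potentials as well \cite{CH,Cu}. Christiansen's argument uses plurisubharmonic functions to pass from one example with many resonances to most members of an analytic family. If most of the boundary is prescribed, no such example is available.

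In even dimensions, Christiansen \cite{C17} obtained the maximal order for every obstacle by bounding a scattering determinant from below on the imaginary axis. There the eigenvalues of $S(i\tau)-I$, where $S$ is the scattering matrix, are purely imaginary, so no factor of the determinant is small. In odd dimensions these eigenvalues are real. As many as $\tau^{n-1}$ factors could a priori be exponentially small, and this would destroy the lower bound. We also work on the imaginary axis, and our main task is to limit the number of small factors.

To state the results, let $\cB$ be an open ball, and let $\cD(\cB)$ be the group of diffeomorphisms of $\R^n$ that equal the identity outside $\cB$. With the $C^\infty$ topology it is a second countable Baire space. A \emph{monotone deformation} is a family $\cO_t=F_t(\cO)$, with $t$ in an open interval, such that:
\begin{itemize}
\item $F_t$ is a smooth family of diffeomorphisms of $\R^n$, equal to the identity outside a fixed compact set;
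\item for each $t$, the outward normal velocity $v_t$ of $\partial\cO_t$ is nonnegative and not identically zero.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $n\ge3$ be odd and let $\cO\subset\R^n$ be an obstacle.
\begin{enumerate}
\item[(i)] For every open ball $\cB$ meeting $\partial\cO$, the set of $F\in\cD(\cB)$ for which
\[
\limsup_{r\to\infty}r^{-n}N_{F(\cO)}(r)>0
\]
contains a dense $G_\delta$ set.
\item[(ii)] If $n\equiv3\pmod4$ and $\cO_t$ is a monotone deformation, then
\[
\liminf_{r\to\infty}r^{-n}N_{\cO_t}(r)>0
\]
for all $t$ outside a set of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

\begin{remark}
Nothing is assumed about the shape of $\cO$, its number of components, or its trapped rays. The ball $\cB$, or the support of $v_t$, may lie deep inside a cavity.
\end{remark}

Theorem \ref{thm:main} rests on the following result, which involves no genericity. Put
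\[
\kappa=\frac{n(n-1)}{n+1}<n-1,
\]
so that $\kappa=3/2$ when $n=3$. We set $\|S(i\tau)^{-1}\|=\infty$ if $S(i\tau)$ is not invertible.

\begin{theorem}\label{thm:every}
Let $n\ge3$ be odd and let $\cO\subset\R^n$ be an obstacle. There are $c,C,R>0$ such that the following hold for all large $\tau$.
\begin{enumerate}
\item[(i)] $S(i\tau)$ has at most $C\tau^\kappa$ eigenvalues in $[-\frac12,\frac12]$, counted with algebraic multiplicity.
\item[(ii)] If $n\equiv3\pmod4$, then
\[
N(R\tau)+C\tau^\kappa\log\|S(i\tau)^{-1}\|\ge c\tau^n.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that $N(r)\ge cr^n$ for every obstacle. Theorem \ref{thm:every} shows what a counterexample in $\R^3$ would require. If $N(r_k)=o(r_k^3)$ along a sequence $r_k\to\infty$, then $\|S(i\tau)^{-1}\|\ge\exp(c\tau^{3/2})$ at \emph{every} $\tau\in[r_k/2R,\,r_k/R]$, for large $k$.
\end{remark}

The idea behind Theorem \ref{thm:every}(i) is as follows. The operator $S(i\tau)-I$ has the same nonzero eigenvalues as a self-adjoint operator $K$ on $L^2(\Gamma)$. Each Euclidean symmetry of the Helmholtz equation gives a pseudodifferential operator $M$ on $\Gamma$ with $MK=-KM^*$, whether or not $\cO$ is symmetric. These operators are almost normal, and the joint ranges of the symbols of $M$ and of $-M^*$ can meet only over the zero section of $T^*\Gamma$. As in the Fuglede--Putnam theorem, this leaves little room for a subspace on which $K$ is bounded above and below.

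The paper is organized as follows. Section \ref{sec:S} constructs $K$ and the operators $M$. Sections \ref{sec:cluster} and \ref{sec:det} prove the two parts of Theorem \ref{thm:every}. Section \ref{sec:monotone} treats monotone deformations and proves Theorem \ref{thm:main}(ii). Section \ref{sec:generic} proves Theorem \ref{thm:main}(i), which for $n\equiv1\pmod4$ needs a second variation argument. Two auxiliary estimates are proved in the appendix.

\section{The scattering matrix at imaginary frequency}\label{sec:S}

\subsection{Reduction to the boundary}

Let $\nu$ be the unit normal of $\Gamma$ pointing into $\Omega$, and let $\tau>0$. For $g\in C^\infty(\Gamma)$, let $u$ and $z$ solve $(\Delta-\tau^2)u=0$ in $\cO$ and $(\Delta-\tau^2)z=0$ in $\Omega$, with boundary value $g$ and with $z$ decaying at infinity. Put $\Lambda_-g=\partial_\nu u$ and $\Lambda_+g=-\partial_\nu z$. The single layer operator $G$ of $-\Delta+\tau^2$ on $\Gamma$ satisfies $G^{-1}=\Lambda_-+\Lambda_+$.

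For $f\in L^2(\Sp)$ define
\[
u_f(x)=\int_{\Sp}e^{-\tau x\cdot\omega}f(\omega)\,d\omega,\qquad \Phi f=u_f|_\Gamma,\qquad (Jf)(\omega)=(-1)^{\frac{n+1}2}f(-\omega).
\]
We normalize $S(\lambda)$ so that it is unitary for real $\lambda$, holomorphic for $\Im\lambda\ge0$, and equal to $I$ in the absence of an obstacle. Writing the scattered wave as a single layer potential and taking its far field gives the standard formula (compare \cite{LP})
\begin{equation}\label{eq:S}
S(i\tau)=I+JA,\qquad A=c_\tau\Phi^*G^{-1}\Phi,\qquad c_\tau=\frac{\tau^{n-2}}{2(2\pi)^{n-1}}.
\end{equation}
By Green's formula and Dirichlet's principle,
\begin{equation}\label{eq:var}
\langle Af,f\rangle=c_\tau\min\Big\{\int_{\R^n}|\nabla z|^2+\tau^2|z|^2:\ z\in H^1(\R^n),\ z=u_f\text{ on }\cO\Big\}.
\end{equation}
Pulling back the integral by a diffeomorphism shows that, for fixed $\tau$, the operator $A$ depends continuously on the obstacle in norm, and smoothly along smooth families.

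The nonzero eigenvalues $\mu_j$ of $JA$ are those of the self-adjoint operator $A^{1/2}JA^{1/2}$. The following monotonicity is due to Lax and Phillips \cite{LP}.

\begin{lemma}\label{lem:mono}
Order the positive and the negative $\mu_j$ separately by decreasing modulus. Then each $|\mu_j|$ is nondecreasing in $A$. In particular, it is nondecreasing in $\cO$.
\end{lemma}

\begin{proof}
If $A_1\le A_2$, then $A_1^{1/2}=CA_2^{1/2}$ for a contraction $C$. Hence $A_1^{1/2}JA_1^{1/2}=C(A_2^{1/2}JA_2^{1/2})C^*$, and the min-max principle applies. By \eqref{eq:var}, $A$ increases with $\cO$.
\end{proof}

Put $h=1/\tau$, and let $\Psi^m$ denote the semiclassical pseudodifferential operators of order $m$ on $\Gamma$ \cite[Appendix E]{DZ}. We regard $\xi\in T^*_x\Gamma$ as a vector of $\R^n$ tangent to $\Gamma$, and write $\jx=(1+|\xi|^2)^{1/2}$. Since $1-h^2\Delta$ is semiclassically elliptic, the operators $h\Lambda_\pm$ belong to $\Psi^1$ and have principal symbol $\jx$; see \cite{Vodev} or \cite[Theorem 5.1]{CdV}. The construction is local near $\Gamma$ and applies on either side. We also set
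\[
L=(1-h^2\Delta_\Gamma)^{1/2},\qquad D=(D_1,\dots,D_n)=-ih\nabla_\Gamma .
\]
These have symbols $\jx$ and $\xi$, and they satisfy $\nu\cdot D=0$ and $\sum_j D_j^*D_j=-h^2\Delta_\Gamma$.

For large $\tau$ there is an invertible elliptic $Q\in\Psi^{1/2}$ with
\[
Q^*Q=hG^{-1}.
\]
Indeed, the symbol calculus gives a self-adjoint elliptic $Q_0$ with $Q_0^{-1}hG^{-1}Q_0^{-1}=I+R_0$, where $R_0\in h^\infty\Psi^{-\infty}$. We take $Q=(I+R_0)^{1/2}Q_0$. Now define
\[
B=(\tau c_\tau)^{1/2}Q\Phi,\qquad K=BJB^*.
\]
Then $A=B^*B$, and $K$ is a self-adjoint smoothing operator on $L^2(\Gamma)$ whose nonzero eigenvalues are the $\mu_j$. We fix an orthonormal basis with $Ke_j=\mu_je_j$, allowing $\mu_j=0$.

\begin{lemma}\label{lem:rank}
For large $\tau$ we have $\|B\|\le e^{C\tau}$, the operator $A$ has at most $C\tau^{n-1}$ eigenvalues in $[1,\infty)$, and
\[
\sum_j\min(1,|\mu_j|)\le C\tau^{n-1}.
\]
\end{lemma}

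\begin{proof}
Truncate the power series of $e^{-\tau x\cdot\omega}$ at degree $m$. The resulting operator has rank at most $C(m+1)^{n-1}$, because its kernel is a polynomial of degree $m$ in $\omega\in\Sp$. The remainder and its $x$-gradient are at most $e^{C\tau}2^{-m}$ on $\Gamma$. So the singular values of $B$, and hence those of $A$ and $K$, are bounded by $\exp(C\tau-cj^{1/(n-1)})$. All three claims follow.
\end{proof}

\subsection{Euclidean symmetries}

By a \emph{Killing field} we mean one of the vector fields $\partial_j$ or $x_j\partial_k-x_k\partial_j$ on $\R^n$. For a vector field $X$ along $\Gamma$ with tangential part $X^T$, put
\[
X_\Gamma=X^T+(X\cdot\nu)\Lambda_-,\qquad M_X=hQX_\Gamma Q^{-1}\in\Psi^1.
\]
If $(\Delta-\tau^2)u=0$ near $\overline\cO$, then $(Xu)|_\Gamma=X_\Gamma(u|_\Gamma)$. Write $M_X=U_X+iV_X$ with $U_X$ and $V_X$ symmetric. Their principal symbols are
\begin{equation}\label{eq:symbols}
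\sigma(U_X)=(X\cdot\nu)\jx,\qquad\sigma(V_X)=X\cdot\xi.
\end{equation}

\begin{lemma}\label{lem:inter}
For every Killing field $X$ we have $M_XK+KM_X^*=0$.
\end{lemma}

\begin{proof}
The operator $E=\Phi J\Phi^*$ has kernel $E(x,y)=\pm\int e^{-\tau(x-y)\cdot\omega}d\omega$. This is a function of $|x-y|$, so $(X_x+X_y)E=0$. It also solves the Helmholtz equation in each variable. As $X_\Gamma$ is a real operator, restriction to $\Gamma\times\Gamma$ gives $X_\Gamma E+EX_\Gamma^*=0$. The claim follows since $K=\tau c_\tau QEQ^*$.
\end{proof}

We will use two bounded functions of $K$:
\[
P=K^2(I+K^2)^{-1},\qquad T=K(I+K^2)^{-1}.
\]
Both are smoothing, and we denote their eigenvalues by $P_j$ and $T_j$. Write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Lemma \ref{lem:freq} in the appendix shows that $\|L^2e_j\|^2\le C\max(1,|\mu_j|^{-1})$ when $\mu_j\neq0$. Together with Lemma \ref{lem:rank}, this gives
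\begin{equation}\label{eq:moments}
\sum_{\mu_j\ne0}P_j\|L^2e_j\|^2\le C\tau^{n-1},\qquad\|T\|_2^2\le C\tau^{n-1}.
\end{equation}

\begin{remark}\label{rem:uniform}
The constants $c,C$ in Sections \ref{sec:S} and \ref{sec:cluster} and in Lemma \ref{lem:freq} come from finitely many terms of the symbol expansions, and hence from finitely many derivatives of the embedding of $\Gamma$. They can be taken to be the same for all obstacles in a $C^\infty$ neighborhood of a given one. Along a compact smooth family of obstacles, the operators $h\Lambda_\pm$ and $Q$ depend smoothly on the parameters in their respective classes, and the threshold for $\tau$ is uniform.
\end{remark}

\section{Small eigenvalues of the scattering matrix}\label{sec:cluster}

For $W\in\Psi^1$ define
\[
\cQ_\pm(W)=\|[P,W]\|_2^2+\|TW\pm WT\|_2^2 .
\]
Write $\mu_j=\tan\theta_j$ with $|\theta_j|<\pi/2$, so that $P_j=\sin^2\theta_j$ and $T_j=\sin\theta_j\cos\theta_j$. Put $s^\pm_{jk}=\sin(\theta_j\pm\theta_k)$. Elementary trigonometry gives
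\[
(P_j-P_k)^2+(T_j\pm T_k)^2=(s^\pm_{jk})^2,\qquad P_j-P_k=s^+_{jk}s^-_{jk}.
\]
With $W_{jk}=\langle We_k,e_j\rangle$, we therefore have
\begin{equation}\label{eq:Q}
\cQ_\pm(W)=\sum_{j,k}(s^\pm_{jk})^2|W_{jk}|^2=\sum_{j,k}\frac{(\mu_j\pm\mu_k)^2}{(1+\mu_j^2)(1+\mu_k^2)}|W_{jk}|^2.
\end{equation}
Terms with $\mu_j=\mu_k=0$ are omitted. In all other terms one of $e_j,e_k$ is smooth, so $W_{jk}$ is defined.

\begin{lemma}\label{lem:Q}
For $W,W'\in\Psi^1$,
\begin{equation}\label{eq:CS}
|\Tr(P[W,W'])|^2\le\cQ_+(W)\,\cQ_-(W').
\end{equation}
For every Killing field $X$,
\begin{equation}\label{eq:flux}
\cQ_+(U_X)=\cQ_-(V_X)\le C\tau^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
Expand the trace in the eigenbasis. The sums converge absolutely by \eqref{eq:moments}, and we obtain
\begin{equation}\label{eq:trace}
\Tr(P[W,W'])=\sum_{j,k}(P_j-P_k)W_{jk}W'_{kj}=\sum_{j,k}s^+_{jk}W_{jk}\;s^-_{jk}W'_{kj}.
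\end{equation}
The Cauchy--Schwarz inequality gives \eqref{eq:CS}.

Let $U=U_X$ and $V=V_X$. Lemma \ref{lem:inter} says that $(\mu_j+\mu_k)U_{jk}=i(\mu_j-\mu_k)V_{jk}$. Multiplying by $\cos\theta_j\cos\theta_k$ gives $s^+_{jk}U_{jk}=is^-_{jk}V_{jk}$. By \eqref{eq:Q} and \eqref{eq:trace},
\[
\cQ_+(U)=\cQ_-(V)=-i\Tr(P[U,V]).
\]
Since $[U,V]\in h\Psi^1$, the last expression is $O(h\tau^{n-1})$ by \eqref{eq:moments}.
\end{proof}

The next lemma says that $T$ is concentrated near $\xi=0$.

\begin{lemma}\label{lem:local}
Let $\Pi=-h^2\Delta_\Gamma(1-h^2\Delta_\Gamma)^{-1}$. Then $\|\Pi^{1/2}T\|_2^2\le C\tau^{n-2}$.
\end{lemma}

\begin{proof}
We identify $T$ with its kernel $T(x,y)$ and put $\varepsilon=\tau^{(n-2)/2}$. All estimates below are in $L^2(\Gamma\times\Gamma)$. By \eqref{eq:moments}, $h\|T\|_2=o(\varepsilon)$. So, at the cost of an error $O(\varepsilon)$, an operator in $\Psi^1$ acting on $T$ may be replaced by another with the same principal symbol. It may also be commuted past a smooth function of $(x,y)$.

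Composition on the right acts on kernels by the transpose in $y$, and transposition replaces $\xi$ by $-\xi$ in the symbol. Thus \eqref{eq:symbols} and \eqref{eq:flux} give, for each Killing field $X$,
\begin{align}
\big(X(x)\cdot\nu(x)\,L_x+X(y)\cdot\nu(y)\,L_y\big)T&=O(\varepsilon),\label{eq:k1}\\
\big(X(x)\cdot D_x+X(y)\cdot D_y\big)T&=O(\varepsilon).\label{eq:k2}
\end{align}
Choose $\chi\in C^\infty(\Gamma\times\Gamma)$ equal to one near the diagonal and supported where $\nu(x)\cdot\nu(y)>1/2$.

We first estimate $\chi T$. Multiply \eqref{eq:k1} for $X=\partial_j$ by $\chi\nu_j(x)$ and sum over $j$. If $b>0$ is a smooth function with $b^2=\nu(x)\cdot\nu(y)$ on the support of $\chi$, we get
\[
(L_x+bL_yb)(\chi T)=O(\varepsilon).
\]
The operator on the left is bounded below by $1$, so $\chi T=O(\varepsilon)$.

Now write $d=x-y$, $\nu=\nu(x)$ and $D=D_x$. Take \eqref{eq:k1} and \eqref{eq:k2} for $x_j\partial_k-x_k\partial_j$. Subtract $y_j$ times the same relations for $\partial_k$, and add $y_k$ times those for $\partial_j$. The terms acting in $y$ cancel, leaving
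\[
(d_j\nu_k-d_k\nu_j)L_xT=O(\varepsilon),\qquad(d_jD_k-d_kD_j)T=O(\varepsilon).
\]
Contract the first relation with $\nu_k$ and the second with $\nu_j$. With $d^T=d-(d\cdot\nu)\nu$, and using $\nu\cdot D=0$, we obtain
\[
d_j^TL_xT=O(\varepsilon),\qquad(d\cdot\nu)D_kT=O(\varepsilon).
\]
The first of these gives $L_x(d_j^TT)=O(\varepsilon)$. As $D_kL^{-1}$ is bounded, it follows that $d^T_jD_kT=O(\varepsilon)$. Combining this with the second gives $d_jD_kT=O(\varepsilon)$ for all $j,k$. Since $1-\chi$ is a combination of the $d_j$ with smooth coefficients, $D_k((1-\chi)T)=O(\varepsilon)$.

Finally, apply $\Pi\le I$ to $\chi T$, and $\Pi\le\sum_k D_k^*D_k$ to $(1-\chi)T$.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem \ref{thm:every}]
Let $\ell$ be the number of $j$ with $|1+\mu_j|\le1/2$. For these $j$ we have $|T_j|\ge2/5$, and $\ell\le C\tau^{n-1}$ by Lemma \ref{lem:rank}. Let $\gamma_1\le\gamma_2\le\cdots$ be the eigenvalues of $-\Delta_\Gamma$. Ky Fan's minimum principle and Weyl's law give
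\[
\|\Pi^{1/2}T\|_2^2=\sum_jT_j^2\langle\Pi e_j,e_j\rangle\ge\frac4{25}\sum_{i=1}^\ell\frac{h^2\gamma_i}{1+h^2\gamma_i}\ge ch^2\ell^{\frac{n+1}{n-1}}-C.
\]
By Lemma \ref{lem:local}, $\ell^{(n+1)/(n-1)}\le C\tau^n$, which is the claim.
\end{proof}

\section{Lower bounds from the scattering determinant}\label{sec:det}

The resonances lie in $\Im\lambda<0$ and are symmetric under $\lambda\mapsto-\bar\lambda$. We need two further known facts. The first is the factorization (\cite{Z97}; see also \cite[\S2]{C08})
\begin{equation}\label{eq:factor}
\det S(\lambda)=e^{ig(\lambda)}\prod_j\frac{E_n(\lambda/\bar\lambda_j)}{E_n(\lambda/\lambda_j)},\qquad E_n(z)=(1-z)e^{z+\dots+z^n/n}.
\end{equation}
Here $g$ is a polynomial of degree at most $n$, and it is real by unitarity. The second is the Weyl law for the scattering phase \cite{M88}: for $\lambda\ge0$,
\begin{equation}\label{eq:phase}
\frac1i\int_0^\lambda(\log\det S)'(s)\,ds=-a\lambda^n+O(1+\lambda^{n-1}).
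\end{equation}
Here $a=a(\cO)=(2\pi)^{1-n}\omega_n\Vol(\cO)$, where $\omega_n$ is the volume of the unit ball.

\begin{lemma}\label{lem:det}
Uniformly for $R\ge2$, $\tau\ge1$ and $0<s\le\tau$,
\begin{multline*}
\log|\det S(is)|=(-1)^{\frac{n-1}2}as^n+\sum_{|\lambda_j|\le R\tau}\log\left|\frac{is-\bar\lambda_j}{is-\lambda_j}\right|\\
+O\big(N(R\tau)+R^{-1}\tau^n+\tau^{n-1}\big).
\end{multline*}
Every term of the sum is nonpositive.
\end{lemma}

\begin{proof}
Split the product \eqref{eq:factor} at $|\lambda_j|=R\tau$. For $|\lambda|\le\tau$ this gives
\[
\det S(\lambda)=e^{ip(\lambda)+\rho(\lambda)}\prod_{|\lambda_j|\le R\tau}\frac{\lambda-\bar\lambda_j}{\lambda-\lambda_j},
\]
where $p$ is a real polynomial of degree at most $n$, depending on $R\tau$. By \eqref{eq:upper},
\[
|\rho(\lambda)|\le C\sum_{|\lambda_j|>R\tau}|\tau/\lambda_j|^{n+1}\le CR^{-1}\tau^n.
\]
The argument of each factor in the product varies by at most $2\pi$ along the real line. Comparison with \eqref{eq:phase} shows that
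\[
p(\lambda)-p(0)+a\lambda^n=O\big(N(R\tau)+R^{-1}\tau^n+\tau^{n-1}\big),\qquad0\le\lambda\le\tau.
\]
The left side is a polynomial of degree at most $n$, so the same bound holds on the disc $|\lambda|\le\tau$. Take imaginary parts at $\lambda=is$. The last assertion holds because $\Im\lambda_j<0$.
\end{proof}

We compare the determinant with the quantity
\[
\Xi(\tau)=\Xi(\cO,\tau)=\frac12\sum_j\log(1+\mu_j^2)\ge0 .
\]

\begin{lemma}\label{lem:compare}
For large $\tau$,
\[
-C\tau^{n-1}-C\tau^\kappa\log\|S(i\tau)^{-1}\|\le\log|\det S(i\tau)|-\Xi(\tau)\le C\tau^{n-1}.
\]
\end{lemma}

\begin{proof}
We have $\det S(i\tau)=\prod_j(1+\mu_j)$. The difference $\log|1+\mu|-\frac12\log(1+\mu^2)$ is at most $C\min(1,|\mu|)$ for all real $\mu$. It is at least $-C\min(1,|\mu|)$ when $|1+\mu|>1/2$. These contributions are summed by Lemma \ref{lem:rank}. By Theorem \ref{thm:every}(i), at most $C\tau^\kappa$ terms remain in the lower bound. Each of them satisfies $|1+\mu_j|\ge\|S(i\tau)^{-1}\|^{-1}$.
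\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{thm:every}]
Here $(-1)^{(n-1)/2}=-1$. Lemmas \ref{lem:det} and \ref{lem:compare} and the inequality $\Xi\ge0$ give
\[
a\tau^n\le CN(R\tau)+C\tau^\kappa\log\|S(i\tau)^{-1}\|+CR^{-1}\tau^n+C\tau^{n-1}.
\]
Fix $R$ with $C/R\le a/2$.
\end{proof}

Call $\tau$ \emph{regular} for $\cO$ if
\[
\log\|S(i\tau)^{-1}\|<\tau^{5/4}.
\]
Since $n-\kappa=2n/(n+1)\ge3/2$, we have
\begin{equation}\label{eq:regular}
\tau^\kappa\log\|S(i\tau)^{-1}\|\le\tau^{n-1/4}\qquad\text{for regular }\tau\ge1.
\end{equation}

\section{Monotone deformations}\label{sec:monotone}

In this section $n\ge3$ is any odd number. We prove:

\begin{proposition}\label{prop:regular}
Let $\cO_t$ be a monotone deformation. For all $t$ outside a set of Hausdorff dimension zero, $2^m$ is regular for $\cO_t$ for all large integers $m$.
\end{proposition}

Fix $\tau$, and let $A_t$ be the operator in \eqref{eq:S} for $\cO_t$. Put $H_t=J+A_t$. This operator is self-adjoint, has discrete spectrum in $(-1,1)$, and satisfies $S_t(i\tau)=JH_t$. Therefore
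\[
\|S_t(i\tau)^{-1}\|^{-1}=\delta(t),\qquad\text{where }\delta(t)=\operatorname{dist}(0,\operatorname{spec}H_t).
\]

We need Hadamard's formula for $A_t$. Let $u=u_f$, let $z$ be the minimizer in \eqref{eq:var}, and put $w=u-z$ in $\Omega_t$. Differentiating the boundary condition gives $\dot z=v_t\partial_\nu w$ on $\Gamma_t$. The values and tangential derivatives of $u$ and $z$ agree on $\Gamma_t$. Hence
\begin{equation}\label{eq:hadamard}
\begin{split}
c_\tau^{-1}\langle\dot A_tf,f\rangle&=\int_{\Gamma_t}v_t\big(|\partial_\nu u|^2-|\partial_\nu z|^2\big)-2\Re\int_{\Gamma_t}v_t\,\partial_\nu z\,\overline{\partial_\nu w}\\
&=\int_{\Gamma_t}v_t|\partial_\nu w|^2,
\end{split}
\end{equation}
where $\partial_\nu z$ is taken from the exterior. In particular, $A_t$ is nondecreasing.

\begin{proof}[Proof of Proposition \ref{prop:regular}]
It suffices to work near a given $t_0$. Lemma \ref{lem:speed} in the appendix provides a compact interval $I$ centered at $t_0$ such that, for $t\in I$ and large $\tau$,
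\begin{equation}\label{eq:speed}
H_tf=\beta f,\quad\|f\|=1,\quad|\beta|\le\tfrac12\qquad\Longrightarrow\qquad\langle\dot A_tf,f\rangle\ge\eta:=e^{-C\tau}.
\end{equation}
Near any $t$, the eigenvalues of $H_t$ in a compact part of $(-1,1)$ are given by differentiable functions. Each derivative equals $\langle\dot A_tf,f\rangle$ for some corresponding unit eigenvector $f$. This follows from \cite[II, \S\S5.4, 6.3]{Kato} after reduction by a Riesz projection. So every branch has slope at least $\eta$ while it lies in $[-\frac12,\frac12]$.

It follows that the set $\mathcal Z=\{t\in I:\delta(t)=0\}$ is discrete. A point $t$ lies in $\mathcal Z$ exactly when $-1$ is an eigenvalue of $A_t^{1/2}JA_t^{1/2}$. By Lemma \ref{lem:mono}, the $j$-th negative eigenvalue of this operator is monotone in $t$. Since $\mathcal Z$ is discrete, that eigenvalue equals $-1$ for at most one $t$. Also $A_t^{1/2}JA_t^{1/2}\ge-A_{\max I}$, so by Lemma \ref{lem:rank} only indices $j\le C\tau^{n-1}$ occur. Thus $\#\mathcal Z\le C\tau^{n-1}$.

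Suppose that $t$ lies in the middle half of $I$ and that $\tau$ is large and not regular for $\cO_t$. Then $\delta(t)\le\exp(-\tau^{5/4})$. Let $s\in I$ minimize $\delta(s)+\frac\eta2|s-t|$. Then $\delta(s)\le\delta(t)$ and $|s-t|\le2\delta(t)/\eta$, so $s$ is an interior point of $I$. If $\delta(s)>0$, then $\delta$ decreases at rate at least $\eta$ in one direction from $s$, which contradicts minimality. Hence $s\in\mathcal Z$.

The set of such $t$ is therefore covered by $C\tau^{n-1}$ intervals of length $4\exp(C\tau-\tau^{5/4})$. Take $\tau=2^m$. For every $\alpha>0$, the $\alpha$-th powers of the lengths of all these intervals have a finite sum over $m$. So the set of $t$ that are covered for infinitely many $m$ has Hausdorff dimension zero.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{thm:main}]
For $t$ as in Proposition \ref{prop:regular}, Theorem \ref{thm:every}(ii) and \eqref{eq:regular} give $N_{\cO_t}(R2^m)\ge c2^{mn}$ for all large $m$. The conclusion follows because $N_{\cO_t}$ is nondecreasing.
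\end{proof}

\section{Generic lower bounds}\label{sec:generic}

Fix an obstacle $\cO$ and an open ball $\cB$ that meets its boundary.

\begin{lemma}\label{lem:Gdelta}
Let $\mathcal M$ be an infinite set of positive integers. The set of $F\in\cD(\cB)$ such that $2^m$ is regular for $F(\cO)$ for infinitely many $m\in\mathcal M$ is a dense $G_\delta$ set.
\end{lemma}

\begin{proof}
Regularity of a given $\tau$ is an open condition on $F$, so the set is a $G_\delta$. For any $F\in\cD(\cB)$, the boundary of $F(\cO)$ meets $\cB$. Extend its unit normal to a smooth vector field. Multiply this field by a nonnegative function in $C_c^\infty(\cB)$ that does not vanish identically on the boundary. For small times, the resulting flow $F_t$ gives a monotone deformation of $F(\cO)$. By Proposition \ref{prop:regular}, $F_t\circ F$ lies in the set for arbitrarily small values of $t$.
\end{proof}

When $n\equiv3\pmod4$, this lemma and Theorem \ref{thm:every}(ii) already prove Theorem \ref{thm:main}(i). When $n\equiv1\pmod4$, the leading term in Lemma \ref{lem:det} is positive. We must then show that $\Xi(\tau)$ is generically not asymptotic to $a\tau^n$.

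\subsection{Variation formulas}

Let $\Gamma_t$ be a smooth family of boundaries, not necessarily monotone, given by embeddings of $\Gamma$ with velocity $Y$. We use the embeddings and their Jacobians to identify $L^2(\Gamma_t)$ unitarily with $L^2(\Gamma)$.

\begin{lemma}\label{lem:variation}
There are symmetric $U,V\in\Psi^1$, smooth in $t$, with principal symbols $(Y\cdot\nu_t)\jx$ and $Y\cdot\xi$, such that
\[
\dot\Xi=2\tau\Tr(PU),\qquad\ddot\Xi=2\tau^2\cQ_+(U)+2\tau\Tr(P\Theta),
\]
where $\Theta=\dot U+i\tau[U,V]\in\Psi^1$.
\end{lemma}

\begin{proof}
The derivative of $u_f$ along the embeddings is $Y_{\Gamma_t}(u_f|_{\Gamma_t})$. The derivatives of $Q$ and of the Jacobian contribute a factor in $\Psi^0$. Hence $\dot B=\tau(U+iV)B$ with $U,V$ as stated, and
\[
\dot K=\tau\big(UK+KU+i[V,K]\big).
\]
This gives $\dot\Xi=\Tr(T\dot K)=2\tau\Tr(PU)$. Next,
\[
\dot P=(I+K^2)^{-1}(K\dot K+\dot KK)(I+K^2)^{-1}.
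\]
By \eqref{eq:Q}, the term $UK+KU$ contributes $\tau\cQ_+(U)$ to $\Tr(\dot PU)$. The commutator term contributes $i\tau\Tr([V,P]U)=i\tau\Tr(P[U,V])$.
\end{proof}

\begin{corollary}\label{cor:cont}
Given an obstacle $\cO$ and $\epsilon>0$, there are a $C^\infty$ neighborhood of $\cO$ and a number $\tau_0$ such that $|\Xi(\cO',\tau)-\Xi(\cO,\tau)|\le\epsilon\tau^n$ for all $\cO'$ in the neighborhood and all $\tau\ge\tau_0$.
\end{corollary}

\begin{proof}
Along the family of inner and outer parallel bodies of $\cO$, Lemma \ref{lem:variation} and \eqref{eq:moments} give $|\dot\Xi|\le C\tau^n$. Any obstacle close to $\cO$ lies between two nearby parallel bodies, and $\Xi$ is monotone by Lemma \ref{lem:mono}.
\end{proof}

\begin{lemma}\label{lem:deficient}
Let $n\equiv1\pmod4$, and suppose that $N(r)=o(r^n)$. Then $\tau^{-n}\Xi(\tau)\to a$ as $\tau\to\infty$ through regular values.
\end{lemma}

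\begin{proof}
Lemmas \ref{lem:det} and \ref{lem:compare} and \eqref{eq:regular} give $\Xi(\tau)\le(a+C/R+o(1))\tau^n$ for regular $\tau$, and $R$ is arbitrary.

For the lower bound, fix $\delta\in(0,1)$. Each term of the sum in Lemma \ref{lem:det} has mean at least $-C_{R,\delta}$ over $s\in[(1-\delta)\tau,\tau]$. There are $o(\tau^n)$ terms. By the upper bound in Lemma \ref{lem:compare}, some $s$ in this interval therefore satisfies
\[
\Xi(s)\ge\big((1-\delta)^na-C/R-o(1)\big)\tau^n .
\]
By scaling, $\Xi(\cO,s)=\Xi((s/\tau)\cO,\tau)$. Apply Corollary \ref{cor:cont}, and let $R\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{Comparison of $\Xi$ with the volume}

Under a boundary corrugation of high frequency, the second variation of the volume stays bounded. We show that this is not true of $\tau^{-n}\Xi$, unless its first variation is small.

\begin{proposition}\label{prop:notvolume}
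Let $n\ge5$ be odd. The set
\[
\mathcal N=\big\{F\in\cD(\cB):\ 2^{-mn}\,\Xi(F(\cO),2^m)\to a(F(\cO))\text{ as }m\to\infty\big\}
\]
has empty interior.
\end{proposition}

\begin{proof}
Suppose not. After replacing $\cO$ by some $F(\cO)$, we may assume that $\mathcal N$ contains a neighborhood of the identity. Choose $\psi\in C^\infty(\Gamma)$ supported in $\cB$, with $0\le\psi\le1$ and $\psi\not\equiv0$. For a large number $q$, put
\[
\varphi_0=\psi,\qquad\varphi_j=\psi\cos qx_j,\qquad\varphi_{n+j}=\psi\sin qx_j\qquad(1\le j\le n).
\]
For $t$ in a small cube about $0\in\R^{2n+1}$, let $\cO_t$ be the obstacle with boundary
\[
\Gamma_t=\Big\{x+\sum_lt_l\varphi_l(x)\nu(x):x\in\Gamma\Big\}.
\]
In the rest of the proof, the size of the cube and the threshold for $\tau=2^m$ may depend on $q$. The constants $c,C$ do not; see Remark \ref{rem:uniform}.

\emph{Step 1: choice of a parameter.} Let $U_l,V_l,\Theta_l$ be the operators of Lemma \ref{lem:variation} for the variable $t_l$. At $t=0$ the symbol of $V_l$ vanishes identically, $\partial_{t_l}(\nu\cdot\nu_t)=0$, and the $t_l$-derivative of the induced metric is $O(|\varphi_l|)$. So the principal symbol of $\Theta_l$ is bounded by $C\jx$ at $t=0$, and by continuity on a small cube. By Lemma \ref{lem:variation} and \eqref{eq:moments},
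\begin{equation}\label{eq:hess}
\big|\tau^{-n}\partial_{t_l}^2\Xi-2\tau^{2-n}\cQ_+(U_l)\big|\le C .
\end{equation}

By assumption, $\tau^{-n}\Xi(\cO_t,\tau)\to a(\cO_t)$. The convergence is uniform, since the first derivatives are bounded. By \eqref{eq:hess}, the functions $\tau^{-n}\Xi+Ct_l^2$ are convex in $t_l$. Hence the first derivatives also converge uniformly on the concentric cube of half the size. It follows that the mean of $\tau^{-n}\partial^2_{t_l}\Xi$ over that cube tends to the mean of $\partial^2_{t_l}a(\cO_t)$.

In normal coordinates, $\Vol(\cO_t)$ involves the values of the $\varphi_l$ but not their derivatives. Thus $|\partial^2_{t_l}a(\cO_t)|\le C$ and $\partial_{t_0}a(\cO_t)\ge c$. For each large $\tau=2^m$ we can therefore choose $t$ so that
\begin{equation}\label{eq:choice}
\sum_{l=1}^{2n}\cQ_+(U_l)\le C\tau^{n-2},\qquad\Tr(PU_0)\ge c\tau^{n-1}.
\end{equation}
From now on all operators refer to this $\cO_t$. Put $\varepsilon=\tau^{(n-2)/2}$.

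\emph{Step 2: test operators.} Using the translation fields, define
\[
Z_0=\Big(I+\sum_{j=1}^nV_{\partial_j}^2\Big)^{-1},\qquad Z_j=V_{\partial_j}Z_0\qquad(1\le j\le n).
\]
Their symbols are $\jx^{-2}$ and $\xi_j\jx^{-2}$. By \eqref{eq:flux}, $\|[P,V_{\partial_j}]\|_2\le C\varepsilon$. The identity $[P,Z_0]=-Z_0[P,Z_0^{-1}]Z_0$ and the Leibniz rule then give
\[
\|[P,Z_j]\|_2\le C\varepsilon\qquad(0\le j\le n).
\]
For $j\ge1$, both $Z_j$ and $Z_j^*$ equal $D_jL^{-2}+O(h)$. So Lemma \ref{lem:local} gives
\[
\|Z_jT\|_2+\|TZ_j\|_2\le C\varepsilon\qquad(1\le j\le n).
\]

For $1\le j\le n$ put
\[
W_j=U_j+iU_{n+j},\qquad W_j'=Z_jW_j^*Z_0.
\]
By \eqref{eq:choice}, $\cQ_+(W_j)\le C\varepsilon^2$, and in particular $\|[P,W_j^*]\|_2\le C\varepsilon$. The operators $W_j^*Z_0$ and $Z_jW_j^*$ have norm at most $C$ for large $\tau$, since their principal symbols are bounded independently of $q$. The Leibniz rule gives $\|[P,W_j']\|_2\le C\varepsilon$. We also have $\|TW_j'\|_2\le C\varepsilon$. Finally $\|W_j'T\|_2\le C\varepsilon$, because $W_j'=W_j^*Z_0Z_j+O_q(h)$. Hence $\cQ_-(W_j')\le C\varepsilon^2$, and \eqref{eq:CS} yields
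\begin{equation}\label{eq:small}
\Big|\Tr\Big(P\,\tau\sum_{j=1}^n[W_j,W_j']\Big)\Big|\le C\tau^{n-1}.
\end{equation}

\emph{Step 3: the commutator.} At $t=0$, the symbols of $W_j$ and $W_j'$ are $\psi e^{iqx_j}\jx$ and $\psi e^{-iqx_j}\xi_j\jx^{-3}$. So the principal symbol of $-\tau\sum_j[W_j,W_j']$ is
\[
q\psi^2\operatorname{div}_\xi\frac{\xi}{\jx^2}+O(1)=q\psi^2\left(\frac{n-1}{\jx^2}-\frac{2|\xi|^2}{\jx^4}\right)+O(1),
\]
where the $O(1)$ term is independent of $q$. This remains true on a sufficiently small cube. As $n\ge5$, the real part is at least $q\psi^2\jx^{-2}-C$. The sharp G\aa rding inequality, \eqref{eq:moments} and \eqref{eq:small} now give
\[
q\sum_jP_j\|\psi L^{-1}e_j\|^2\le C\tau^{n-1}.
\]
On the other hand, $U_0=L^2(\nu\cdot\nu_t)\psi L^{-1}+O_q(h)$. By the Cauchy--Schwarz inequality and \eqref{eq:moments},
\[
\Tr(PU_0)\le\sum_{\mu_j\ne0}P_j\|\psi L^{-1}e_j\|\,\|L^2e_j\|+O_q(\tau^{n-2})\le Cq^{-1/2}\tau^{n-1}+O_q(\tau^{n-2}).
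\]
Taking $q$ large and then $\tau$ large contradicts \eqref{eq:choice}.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem \ref{thm:main}]
Only the case $n\equiv1\pmod4$ remains. Put
\[
\Upsilon_m(F)=2^{-mn}\,\Xi(F(\cO),2^m)-a(F(\cO)).
\]
Let $F_0\notin\mathcal N$. By Corollary \ref{cor:cont}, there are an open neighborhood $\mathcal U$ of $F_0$, a constant $c>0$ and an infinite set $\mathcal M$ such that $|\Upsilon_m|\ge c$ on $\mathcal U$ for all $m\in\mathcal M$. In particular $\mathcal N$ is closed, so it is nowhere dense by Proposition \ref{prop:notvolume}.

Suppose that $F\in\mathcal U$ belongs to the dense $G_\delta$ set that Lemma \ref{lem:Gdelta} associates with $\mathcal M$. Then $\Upsilon_m(F)$ does not tend to zero along the $m$ for which $2^m$ is regular. By Lemma \ref{lem:deficient}, $N_{F(\cO)}(r)$ is not $o(r^n)$. So the set of $F$ with $N_{F(\cO)}(r)=o(r^n)$ is meager in $\mathcal U$. Countably many such $\mathcal U$ cover the complement of $\mathcal N$, and hence this set is meager in $\cD(\cB)$.
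\end{proof}

\appendix

\section{Estimates for eigenfunctions}

The first lemma bounds the frequency of the eigenfunctions of $K$. It was used in \eqref{eq:moments}.

\begin{lemma}\label{lem:freq}
Let $\tau$ be large, and let $Ke=\mu e$ with $\|e\|=1$ and $\mu\ne0$. Then $\|L^2e\|^2\le C\max(1,|\mu|^{-1})$.
\end{lemma}

\begin{proof}
Write $M_j=M_{\partial_j}$ and define
\[
a_m^2=\sum_{j_1,\dots,j_m=1}^n\|M_{j_1}\cdots M_{j_m}e\|^2,\qquad a_0=1.
\]
The operator $\mathcal L=\sum_j M_j^*M_j$ has principal symbol $1+2|\xi|^2$. The operators $\mathcal L^2$ and $\sum_{j,k}M_j^*M_k^*M_kM_j$ are elliptic of order four and differ by an element of $h\Psi^3$. By G\aa rding's inequality, $a_{m+1}\ge ca_m$, $a_2\ge c\|L^2e\|$, and
\[
\|\mathcal Lg\|^2\le(1+Ch)\sum_{j,k}\|M_kM_jg\|^2,\qquad g\in C^\infty(\Gamma).
\]
Now $a_m^2$ is the sum of $\langle\mathcal Lg,g\rangle$ over $g=M_{j_1}\cdots M_{j_{m-1}}e$. The Cauchy--Schwarz inequality gives
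\[
a_m^2\le(1+Ch)\,a_{m-1}a_{m+1}.
\]
Put $r_l=a_{l+1}/a_l$ and $m=\lceil\tau\rceil$. Since $(1+Ch)^m\le C$, we get $r_l\ge cr_1$ for $1\le l<m$, and also $c\le r_0\le Cr_1$. Thus $a_m\ge c(cr_1)^{m-1}$.

On the other hand, $M_jB=-B\omega_j$, where $\omega_j$ is multiplication by a coordinate function on the sphere. Since $e=\mu^{-1}BJB^*e$, Lemma \ref{lem:rank} gives
\[
a_m\le|\mu|^{-1}\|B\|^2\le|\mu|^{-1}C^m.
\]
Therefore $r_1\le C|\mu|^{-1/(m-1)}$, and $a_2^2=r_0^2r_1^2\le C|\mu|^{-4/(m-1)}$. This proves the lemma once $m\ge5$.
\end{proof}

The second lemma uses interior stability for the elliptic Cauchy problem \cite{ARRV}, in the following form. Let $\mathcal V$ be a bounded connected open set, $\Sigma$ a nonempty smooth open piece of its boundary, and $\mathcal V'\Subset\mathcal V$. Let $W\in H^1(\mathcal V)$ solve $\operatorname{div}(\mathsf a\nabla W)=0$, where $\mathsf a$ is symmetric, Lipschitz and uniformly elliptic. Suppose that $W=0$ on $\Sigma$ and that its conormal derivative has norm at most $\eta$ in $L^2(\Sigma)$. Then
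\begin{equation}\label{eq:cauchy}
\|W\|_{L^2(\mathcal V')}\le C\eta^\alpha\big(\|W\|_{L^2(\mathcal V)}+\eta\big)^{1-\alpha}.
\end{equation}
The constants $C$ and $\alpha\in(0,1)$ depend only on the three sets and on the ellipticity and Lipschitz bounds for $\mathsf a$.

\begin{lemma}\label{lem:speed}
Let $\cO_t$ be a monotone deformation and fix $t_0$. There is a constant $C$ such that \eqref{eq:speed} holds for all $t$ near $t_0$ and all large $\tau$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that the ball $B_\rho=\{|x|<\rho\}$ contains the obstacles and the support of the deformation compactly. Choose an open connected piece of $\Gamma_{t_0}$ on which $v_{t_0}$ has a positive lower bound. Let $\Sigma_t\subset\Gamma_t$ be its image under $F_t\circ F_{t_0}^{-1}$. Then $v_t\ge c$ on $\Sigma_t$ for $t$ near $t_0$.

Let $f$ be as in \eqref{eq:speed} and $w$ as in \eqref{eq:hadamard}, and put $\sigma=\partial_\nu w=G^{-1}\Phi f$. We have $c_\tau\Phi^*\sigma=A_tf=(\beta-J)f$, which has norm at least $1/2$. Therefore
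\begin{equation}\label{eq:sigma}
\|\sigma\|_{L^2(\Gamma_t)}\ge e^{-C\tau}.
\end{equation}
Also $\|\sigma\|_{L^2(\Gamma_t)}\le e^{C\tau}$, and $|w|\le e^{C\tau}$ on $\Omega_t\cap B_{\rho+2}$ by the maximum principle.

We remove the parameter $\tau$ from the equation by adding a variable, as in \cite{LR}. The function $W(x,s)=w(x)\cos\tau s$ is harmonic in the connected set $(\Omega_t\cap B_{\rho+2})\times(-2,2)$ and vanishes on $\Gamma_t\times(-2,2)$. Pull back to $t=t_0$ and apply \eqref{eq:cauchy}. This gives, uniformly for $t$ near $t_0$,
\[
\|w\|_{L^2(B_{\rho+1}\setminus B_\rho)}\le e^{C\tau}\|\sigma\|^\alpha_{L^2(\Sigma_t)}.
\]
Since $(\Delta-\tau^2)w=0$ and $w=0$ on $\Gamma_t$, boundary regularity and Caccioppoli's inequality give
\[
\|\sigma\|_{L^2(\Gamma_t)}\le C\tau^2\|w\|_{H^1(\Omega_t\cap B_\rho)}\le C\tau^2\|w\|_{L^2(B_{\rho+1}\setminus B_\rho)}.
\]
Combining the last two estimates with \eqref{eq:sigma} shows that $\|\sigma\|_{L^2(\Sigma_t)}\ge e^{-C\tau}$. The lemma now follows from \eqref{eq:hadamard}.
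\end{proof}

\end{document}
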